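\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[french,english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremf}{Th\'eor\`eme}
\newtheorem{corollaryf}[theoremf]{Corollaire}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Vol}{\mathrm{Vol}}

\title{The Markus conjecture for convex affine manifolds\\ and for manifolds containing a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed convex affine manifold with parallel volume is complete. This settles the convex case of Markus's conjecture in every dimension. It follows from a statement about all closed affine manifolds with parallel volume: their holonomy preserves no nonempty proper convex set. We also prove that such a manifold, convex or not, is complete as soon as the geodesics leaving one point in an open half-space of directions are complete.

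\medskip
\begin{otherlanguage}{french}
\noindent{\bf R\'esum\'e. La conjecture de Markus pour les vari\'et\'es affines convexes ou contenant un demi-espace.}
Nous montrons qu'une vari\'et\'e affine ferm\'ee \`a volume parall\`ele est compl\`ete d\`es qu'elle est convexe, ou d\`es que son rev\^etement universel contient un demi-espace. Son holonomie ne pr\'eserve jamais de convexe propre non vide.
\end{otherlanguage}
\end{abstract}

\begin{otherlanguage}{french}
\section*{Version fran\c{c}aise abr\'eg\'ee}

Soit $M$ une vari\'et\'e affine ferm\'ee de dimension $n$. On dit que $M$ est \`a volume parall\`ele si son holonomie pr\'eserve la mesure de Lebesgue de $\R^n$. Selon la conjecture de Markus, $M$ devrait alors \^etre compl\`ete.

\begin{theoremf}
Si $M$ est \`a volume parall\`ele, les seuls convexes de $\R^n$ invariants par l'holonomie sont $\emptyset$ et $\R^n$.
\end{theoremf}

\begin{corollaryf}
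Une vari\'et\'e affine ferm\'ee, convexe et \`a volume parall\`ele est compl\`ete.
\end{corollaryf}

Ce corollaire \'etait connu jusqu'en dimension $5$ \cite{JK}. L'\'enonc\'e suivant ne suppose aucune convexit\'e.

\begin{theoremf}
Si $M$ est \`a volume parall\`ele et si un ouvert de son rev\^etement universel se d\'eveloppe hom\'eomorphiquement sur un demi-espace ouvert, alors $M$ est compl\`ete.
\end{theoremf}

Les deux preuves reposent sur le m\^eme principe. Le volume de $M$ est l'int\'egrale du jacobien de n'importe quelle application lipschitzienne \'equivariante du rev\^etement universel dans $\R^n$. En projetant sur des convexes, on construit une telle application de volume trop petit. Le cas g\'en\'eral de la conjecture reste ouvert.
\end{otherlanguage}

\section{Historical introduction}

Benz\'ecri \cite{Be} proved that a closed affine surface has zero Euler characteristic, and Milnor \cite{Mi} derived this from a bound on the Euler number of flat plane bundles. Chern's conjecture predicts the same vanishing in all dimensions. Kostant and Sullivan \cite{KS} established it for complete affine manifolds, so the difficulty lies with the incomplete ones. Bucher and Gelander \cite{BG} excluded all affine structures, complete or not, on closed manifolds locally isometric to a product of hyperbolic planes, by means of a sharp Milnor--Wood inequality. Klingler \cite{Kl} proved Chern's conjecture for manifolds with parallel volume.

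Markus \cite{Ma} conjectured that in this last situation incomplete structures do not occur at all: \emph{a closed affine manifold with parallel volume is complete}. This is known for nilpotent holonomy, by Fried, Goldman and Hirsch \cite{FGH}. Carri\`ere \cite{Ca} proved it for holonomy of discompacity at most one, which includes flat Lorentzian manifolds. Tholozan \cite{Th} treated some further holonomy groups, assuming that the developing map is injective. The conjecture is open in every dimension $n\ge3$.

The characteristic class relevant here is the top exterior power of the radiance obstruction, studied by Goldman and Hirsch \cite{GH84}. Let $\omega$ be the standard volume form of $\R^n$, and let $M$ be a closed oriented affine manifold with parallel volume. All equivariant maps $s$ from the universal cover of $M$ to $\R^n$ are equivariantly homotopic, and therefore
\begin{equation}\label{eq:vol}
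\int_M s^*\omega=\Vol(M).
\end{equation}
Goldman and Hirsch deduced that the holonomy preserves no proper affine subspace. In \cite{GH86} they showed that it preserves no nonempty proper algebraic subset either.

These results do not decide the case of a convex domain $\Omega\subset\R^n$, whose boundary may well be Zariski dense. If $\Omega$ contains no line and has a compact quotient, it is a cone by a theorem of Vey \cite{Ve}. Its apex is then a fixed point, and \cite{GH84} applies. If $\Omega$ contains lines, it has the form $\R^k\times C$. The holonomy need not act discretely on $C$, and a change of volume on $C$ might be compensated on $\R^k$. Jo and Kim \cite{JK} proved Markus's conjecture for convex manifolds of dimension at most $5$, and in higher dimensions under an extra hypothesis on the automorphism group of the domain. To our knowledge the general convex case has remained open.

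In this note we settle it, and we treat a second class of manifolds which are not assumed convex. We use neither algebraic groups nor the structure theory of convex domains. Instead we apply (\ref{eq:vol}) to maps that are only Lipschitz, obtained by projecting onto convex sets. The identity (\ref{eq:vol}), and its use to rule out invariant sets, are due to Goldman and Hirsch. Half-spaces in the universal cover appear in Fried's classification of similarity manifolds \cite{Fr} and in Choi's convex--concave decomposition \cite{Ch}. Our choice of a deepest half-space through each point is modelled on the maximal balls of Kulkarni and Pinkall \cite{KP}. We do not prove Markus's conjecture, or Chern's, in general.

\section{Statement of results}

Let $M$ be a connected affine $n$-manifold, with universal cover $X$ and fundamental group $\pi$. Write $V=\R^n$. Denote by $D:X\to V$ the developing map, by $h:\pi\to\mathrm{Aff}(V)$ the holonomy, and by $\ell(\gamma)$ the linear part of $h(\gamma)$. We say that $M$ has \emph{parallel volume} if $|\det\ell(\gamma)|=1$ for all $\gamma\in\pi$. It is \emph{convex} if $D$ is injective with convex image. It is \emph{complete} if $D$ is bijective, or equivalently if all geodesics are defined for all time.

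\begin{theorem}\label{thm:convex}
Let $M$ be a closed affine manifold with parallel volume. The only convex subsets of $V$ invariant under $h(\pi)$ are $\emptyset$ and $V$.
\end{theorem}

Equivalently, the convex hull of every orbit of the holonomy is $V$. In particular the developing image never lies in a half-space. Applying the theorem to a convex developing image gives:

\begin{corollary}\label{cor:markus}
A closed convex affine manifold with parallel volume is complete.
\end{corollary}

As far as we know, Corollary \ref{cor:markus} is new for $n\ge6$; for $n\le5$ it is due to Jo and Kim \cite{JK}. It reduces Markus's conjecture to proving convexity, which is the first step of Carri\`ere's argument in discompacity one \cite{Ca}.

Our second theorem concerns manifolds that are large in one place, with no global hypothesis on $D$. A \emph{half-space in $X$} is an open subset of $X$ which $D$ maps homeomorphically onto an open half-space of $V$.

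\begin{theorem}\label{thm:half}
Let $M$ be a closed affine manifold with parallel volume. If $X$ contains a half-space, then $M$ is complete.
\end{theorem}

Together the two theorems show that completeness can be tested at a single point.

\begin{corollary}\label{cor:equiv}
For a closed affine manifold $M$ with parallel volume, the following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is complete;
\item[(ii)] $M$ is convex;
\item[(iii)] some point of $X$ is joined to every point of $X$ by a geodesic segment;
\item[(iv)] for some $x\in M$, the exponential map is defined on an open half-space of $T_xM$.
\end{enumerate}
\end{corollary}

Thus in a counterexample to Markus's conjecture, the initial vectors of the incomplete geodesic rays at any point $x$ would generate $T_xM$ as a convex cone. Corollary \ref{cor:equiv} applies in particular to closed flat pseudo-Riemannian manifolds of arbitrary signature.

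Neither parallel volume nor compactness can be dropped. The quotient of the open orthant by the diagonal group $\{2^k:k\in\mathbb Z\}^n$ is closed, convex and incomplete. The Hopf manifold $(V\setminus\{0\})/\langle 2\rangle$, $n\ge2$, is closed and incomplete, and its universal cover contains half-spaces. The quotient of the open quadrant by $\langle\mathrm{diag}(2,1/2)\rangle$ is convex and incomplete, and has parallel volume.

\section{Proofs of Theorems \ref{thm:convex} and \ref{thm:half}}

Throughout, $M$ is closed and has parallel volume. Passing to the orientation cover changes neither $X$ nor $D$, so we assume that $\det\ell(\gamma)=1$ for all $\gamma$. Then $D^*\omega$ descends to a volume form $\omega_M$ on $M$, and we set $\Vol(M)=\int_M\omega_M>0$.

We identify each tangent space of $X$ with $V$ by means of $D$. Fix a Riemannian metric on $M$. It lifts to a smooth family $(g_x)_{x\in X}$ of inner products on $V$ such that $\ell(\gamma)$ is an isometry from $g_x$ to $g_{\gamma x}$.

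A map $s:X\to V$ is \emph{equivariant} if $s(\gamma x)=h(\gamma)s(x)$ for all $\gamma$ and $x$. This means that $s-D$ descends to a vector field on $M$. If $s$ is also locally Lipschitz, its Jacobian determinant $J_s$ in affine charts is defined almost everywhere and descends to a bounded function on $M$.

We use two standard facts about Lipschitz maps between open subsets of $\R^n$; see \cite[Chapter 3]{EG}. The differential vanishes almost everywhere on the zero set of the map. If the image has measure zero, then the Jacobian vanishes almost everywhere, by the area formula.

The first lemma is the Lipschitz form of (\ref{eq:vol}).

\begin{lemma}\label{lem:vol}
If $s:X\to V$ is equivariant and locally Lipschitz, then $\int_MJ_s\,\omega_M=\Vol(M)$.
\end{lemma}

\begin{proof}
Write $s=D+u$, and suppose first that $u$ is smooth. Put $s_t=D+tu$ and
\[
\alpha_t(w_1,\dots,w_{n-1})=\omega(u,ds_t(w_1),\dots,ds_t(w_{n-1})).
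\]
Since $\det\ell=1$, the form $\alpha_t$ descends to $M$. We have $\partial_t(s_t^*\omega)=d\alpha_t$, so by Stokes' theorem $\int_Ms_t^*\omega$ is independent of $t$.

In general, approximate the Lipschitz vector field $u$ on $M$ by smooth vector fields in the Sobolev space $W^{1,n}$. The Jacobian $\det(I+du)$ is a polynomial of degree $n$ in $du$, so the Jacobians converge in $L^1$.
\end{proof}

For a nonempty closed convex set $C\subset V$, a point $y\in V$ and an inner product $g$, let $P_C(y,g)$ denote the point of $C$ nearest to $y$ for $g$.

\begin{lemma}\label{lem:proj}
Let $p=P_C(y,g)$ and $p'=P_C(y',g')$, and let $|\cdot|$ be the norm of $g'$. Suppose that $|g'(a,b)-g(a,b)|\le\varepsilon|a||b|$ for all $a,b\in V$. Then
\[
|p'-p|\le|y'-y|+\varepsilon\,|y-p|.
\]
\end{lemma}

\begin{proof}
Put $d=p'-p$. Since $C$ is convex, $g(y-p,d)\le0$ and $g'(y'-p',d)\ge0$. Hence
\[
|d|^2\le g'(y'-p,d)\le g'(y'-y,d)+(g'-g)(y-p,d)\le\bigl(|y'-y|+\varepsilon|y-p|\bigr)|d|.\qedhere
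\]
\end{proof}

It follows that if $y$ is a smooth map from an open subset of $X$ to $V$, then $x\mapsto P_C(y(x),g_x)$ is locally Lipschitz. If $y$ avoids the interior of $C$, this map takes its values in $\partial C$. The boundary of a convex set has measure zero, so in that case the Jacobian vanishes almost everywhere.

\subsection*{Proof of Theorem \ref{thm:convex}}

Suppose that $h(\pi)$ preserves a convex set $K\ne\emptyset,V$. Its closure is again a proper convex subset, so we may assume that $K$ is closed. We look for a smooth equivariant map $y:X\to V$ avoiding the interior of $K$.

Let $R=\{w\in V:K+w\subset K\}$ be the recession cone of $K$, and let $L=R\cap(-R)$. Then $L$ is a proper linear subspace of $V$, and both $R$ and $L$ are invariant under $\ell(\pi)$. There are three cases.

\begin{enumerate}
\item \emph{$K$ has empty interior.} Take $y=D$.

\item \emph{$K$ has nonempty interior and $R=L$.} The image of $K$ in $V/L$ is closed and convex, has nonempty interior and contains no ray. It is therefore compact, and its barycentre is fixed by the induced affine action of $\pi$. The preimage of the barycentre is a proper invariant affine subspace of $V$. We replace $K$ by this subspace and are in the first case.

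\item \emph{$K$ has nonempty interior and $R\ne L$.} The set $R\setminus L$ is convex. Indeed, if $w,w'\in R$ and $w+w'\in L$, then $-w=w'-(w+w')\in R$, so that $w\in L$.

Choose $k\in K$ and $w\in R\setminus L$. Choose also a smooth compactly supported function $\varphi\ge0$ on $X$ with $\sum_{\gamma}\varphi(\gamma^{-1}x)=1$ for all $x$. Define
\[
\sigma(x)=\sum_{\gamma\in\pi}\varphi(\gamma^{-1}x)\,h(\gamma)k,\qquad
v(x)=\sum_{\gamma\in\pi}\varphi(\gamma^{-1}x)\,\ell(\gamma)w .
\]
Then $\sigma(x)\in K$ and $v(x)\in R\setminus L$, and $\sigma-tv$ is smooth and equivariant for every $t$.

We have $-v(x)\notin R$. As $K$ is closed and convex, the ray $\sigma(x)-tv(x)$, $t\ge0$, leaves $K$ and does not return. So the invariant open sets
\[
\{x\in X:\sigma(x)-tv(x)\notin K\},\qquad t\ge0,
\]
increase with $t$ and cover $X$. Since $M$ is compact, one of them is all of $X$. For that value of $t$, take $y=\sigma-tv$.
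\end{enumerate}

In each case $s(x)=P_K(y(x),g_x)$ is equivariant and locally Lipschitz, and $J_s=0$ almost everywhere. Lemma \ref{lem:vol} gives $\Vol(M)=0$, which is absurd. \qed

\subsection*{Proof of Theorem \ref{thm:half}}

Call an open subset of $X$ a \emph{convex chart} if $D$ maps it homeomorphically onto a convex open set. If two convex charts meet, then $D$ is injective on their union. Indeed, the two local inverses of $D$ agree on a nonempty open and closed subset of the intersection of the two images, and this intersection is connected. Consequently $D$ is injective on any union of convex charts having a point in common.

Note also that if $D$ maps an open set $U\subset X$ bijectively onto $V$, then $M$ is complete. For $U$ is the fixed point set of the continuous map $(D|_U)^{-1}\circ D$, so it is closed, and hence equal to $X$.

Assume now that $M$ is incomplete and that the union $X_0$ of all half-spaces in $X$ is nonempty. The set $X_0$ is open and invariant. We shall construct an equivariant locally Lipschitz map which is degenerate on $X_0$ and equal to $D$ elsewhere.

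If $H$ is a half-space and $x\in H$, the \emph{depth} of $H$ at $x$ is the $g_x$-distance from $D(x)$ to $V\setminus D(H)$. We need the following observation.
\begin{quote}
$(*)$ For every $x_0\in X$ and $\varepsilon>0$, there are arbitrarily small neighbourhoods $B$ of $x_0$ such that every half-space of depth at least $\varepsilon$ at some point of $B$ contains $B$.
\end{quote}
To see this, take a convex chart $B$ so small that $D(B)$ has $g_x$-diameter less than $\varepsilon$ for all $x\in B$. For such a half-space $H$ we have $D(B)\subset D(H)$. Since $D$ is injective on $B\cup H$, we get $B\subset H$.

\medskip
\noindent\emph{Step 1: the deepest half-space.} For $x\in X_0$, let $U_x$ be the union of the half-spaces containing $x$. Then $D$ is injective on $U_x$. The set
\[
C_x=V\setminus D(U_x)
\]
is an intersection of closed half-spaces, so it is closed and convex. It does not contain $D(x)$, and it is nonempty because $M$ is incomplete. Put
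\[
p(x)=P_{C_x}(D(x),g_x),\qquad \delta(x)=|p(x)-D(x)|_{g_x}>0 .
\]
The open half-space
\[
A_x=\{z\in V:\ g_x\bigl(z-p(x),\,D(x)-p(x)\bigr)>0\}
\]
misses $C_x$. It therefore lifts to a half-space $H_x\subset U_x$, which contains $x$ and has depth $\delta(x)$ at $x$.

If $H$ is any half-space containing $x$, then $p(x)\notin D(H)$, so the depth of $H$ at $x$ is at most $\delta(x)$. If equality holds, the boundary of $D(H)$ is tangent at $p(x)$ to the $g_x$-ball of radius $\delta(x)$ about $D(x)$. Then $D(H)=A_x$ and $H=H_x$. Thus $H_x$ is the unique half-space of maximal depth at $x$.

\medskip
\noindent\emph{Step 2: locally, $p$ is the projection onto a fixed convex set.} Let $x_0\in X_0$ and $\varepsilon=\delta(x_0)/2$. Choose a neighbourhood $B\subset H_{x_0}$ of $x_0$ as in $(*)$, so small that $H_{x_0}$ has depth at least $\varepsilon$ at every point of $B$. We claim that
\begin{equation}\label{eq:local}
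p(x)=P_{C_{x_0}}(D(x),g_x)\qquad\text{for all }x\in B.
\end{equation}
Let $q$ be the right-hand side. Since $\delta(x)\ge\varepsilon$, the half-space $H_x$ contains $x_0$ by $(*)$. So $D(H_x)$ misses $C_{x_0}$, and $|q-D(x)|_{g_x}\ge\delta(x)$.

On the other hand, the open half-space $\{z:g_x(z-q,D(x)-q)>0\}$ misses $C_{x_0}$, and lifts to a half-space $H\subset U_{x_0}$. This lift contains $x$, because $x\in U_{x_0}$ and $D$ is injective on $U_{x_0}$. Its depth at $x$ is $|q-D(x)|_{g_x}\ge\delta(x)$. By Step 1 we have $H=H_x$, and hence $q=p(x)$. This proves (\ref{eq:local}).By (\ref{eq:local}) and Lemma \ref{lem:proj}, $p$ is locally Lipschitz on $X_0$. As $D(B)$ misses $C_{x_0}$, we also get $J_p=0$ almost everywhere on $X_0$.

\medskip
\noindent\emph{Step 3: extension to $X$.} Define $s=p$ on $X_0$ and $s=D$ on $X\setminus X_0$. This map is equivariant. Put $u=s-D$ and extend $\delta$ by zero, so that $|u(x)|_{g_x}=\delta(x)$ everywhere.

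If $x_0\notin X_0$ and $\varepsilon>0$, then $(*)$ shows that $\delta<\varepsilon$ near $x_0$. Hence $u$ is continuous on $X$, and $\delta$ is bounded because $M$ is compact.

Let $B$ be a relatively compact convex chart on which $x\mapsto g_x$ is Lipschitz. By (\ref{eq:local}), Lemma \ref{lem:proj} and the bound on $\delta$, there is a single constant $\Lambda$ such that $u$ is locally $\Lambda$-Lipschitz on $B\cap X_0$, for a fixed norm on $V$. Moreover $u$ is continuous and vanishes on $B\setminus X_0$. Restricting to segments, we see that $u$ is $\Lambda$-Lipschitz on $B$. So $s$ is locally Lipschitz on $X$. Almost everywhere on $X\setminus X_0$ we have $du=0$, and thus $J_s=1$.

\medskip
Let $M_0$ be the image of $X_0$ in $M$, a nonempty open set. Steps 2 and 3 and Lemma \ref{lem:vol} now give the contradiction
\[
\Vol(M)=\int_MJ_s\,\omega_M=\Vol(M\setminus M_0)<\Vol(M). \tag*{\qedsymbol}
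\]

\subsection*{Proof of Corollary \ref{cor:equiv}}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) and (i)$\Rightarrow$(iv) are clear. For the others, recall that $D(\exp_xw)=D(x)+w$ whenever $x\in X$ and $\exp_xw$ is defined.

Assume (iii), so that $\exp_x$ is onto $X$ for some $x$. By the formula above, $D$ is injective and $\Omega=D(X)$ is star-shaped about $D(x)$. Let $K$ be the set of points about which $\Omega$ is star-shaped. If $a,b\in K$ and $z\in\Omega$, then $\Omega$ contains the triangle with vertices $a,b,z$. Hence $K$ is convex. It is also nonempty and invariant, so $K=V$ by Theorem \ref{thm:convex}. Therefore $\Omega=V$, and $M$ is complete.

Assume (iv), and lift $x$ to $X$. By the same formula, $\exp_x$ maps the given open half-space of $T_xX$ onto a half-space in $X$. Theorem \ref{thm:half} shows that $M$ is complete. \qed

\end{document}
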